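\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Einstein--Yang--Mills black holes]{Soliton resolution for spherically symmetric Einstein--Yang--Mills black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $SU(2)$ Einstein--Yang--Mills equations in spherical symmetry with a purely magnetic connection. This system has infinitely many static black holes of each horizon radius. We prove that once a trapped sphere has formed, the exterior converges to a single static black hole, which is Schwarzschild, Reissner--Nordstr\"om or colored. All remaining energy is radiated to null infinity: the final Bondi mass equals the mass of the limit. The data may be arbitrarily large, and no a priori bound or non--extremality condition is imposed on the solution.
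\end{abstract}

\maketitle

\section{Introduction}

This paper determines the final state of a spherically symmetric black hole coupled to a magnetic Yang--Mills field. We show that the exterior settles down to one static solution, and that this solution and the radiation together account for all of the energy. We begin with some background and then describe the model.

The final state conjecture of general relativity predicts that the exterior of a black hole relaxes to a stationary state by emitting radiation. For large data, results of this kind are known for certain spherically symmetric models. Christodoulou~\cite{Chr} treated the massless scalar field. Dafermos and Rodnianski~\cite{DR05} proved decay rates for non--extremal black holes of the Einstein--Maxwell--scalar field system. In those models the static black holes carry no scalar field, and the task is to show that the field decays.

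The Einstein--Yang--Mills system is the standard example in which the matter need not decay. After the discovery of its solitons by Bartnik and McKinnon~\cite{BM}, \emph{colored} black holes were found in~\cite{VG,Biz,KM}. Their existence, with any horizon radius and any number of nodes, was proved in~\cite{SWY,BFM}. They are linearly unstable~\cite{SZ}. Numerical studies of collapse indicate that a black hole generically tends to Schwarzschild, while colored and Reissner--Nordstr\"om black holes appear at thresholds~\cite{CHM,Rin}. The same picture was found numerically on a fixed Schwarzschild background~\cite{BRZ}, where small data decay~\cite{GH} and the instability of the nontrivial static fields~\cite{HH} have been proved. The large data problem is thus one of soliton resolution, with infinitely many possible limits. To our knowledge it has remained open.

For wave equations on a fixed background, soliton resolution has been attacked by the channels of energy method of Duyckaerts, Kenig and Merle~\cite{DKM}. It was applied to exterior wave maps in~\cite{KLS}, and in~\cite{JLX} to an equation with many unstable steady states. Our starting point is the work of Lawrie and Rodriguez~\cite{LR} on the Adkins--Nappi model. (The Skyrme model itself was recently treated by Jeong~\cite{Jeo}.) The central idea of~\cite{LR} is that a solution which does not radiate must agree, outside a light cone, with a solution of the stationary ODE, so that a global study of that ODE identifies it. We carry this idea over to a dynamical spacetime. The Raychaudhuri equations take the place of the linear exterior energy estimate. They also supply the compactness which in~\cite{LR} rests on an assumed bound for a critical norm.

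\subsection{Einstein--Yang--Mills black holes}
Write the metric and the connection as
\[
g=-\Omega^2\,du\,dv+r^2(d\vartheta^2+\sin^2\vartheta\,d\varphi^2),\qquad
w\,T_1\,d\vartheta+(w\,T_2\sin\vartheta+T_3\cos\vartheta)\,d\varphi,
\]
where $T_j$ is the usual basis of $\mathfrak{su}(2)$ and $\Omega,r,w$ depend on $(u,v)$. Put
\[
Q=1-w^2,\qquad f=wQ,\qquad A=-4\Omega^{-2}r_ur_v,\qquad m=\tfrac r2(1-A).
\]
Here $m$ is the Hawking mass. In the units of~\cite{BM} the field equations are
\begin{equation}\label{eq:eym}
\begin{gathered}
w_{uv}=\frac{\Omega^2f}{4r^2},\qquad (r^2)_{uv}=-\frac{\Omega^2}2\Big(1-\frac{Q^2}{r^2}\Big),\\
(\log r\Omega^2)_{uv}=\frac{\Omega^2}{4r^2}\Big(1-\frac{3Q^2}{r^2}\Big),
\end{gathered}
\end{equation}
together with the Raychaudhuri constraints
\begin{equation}\label{eq:ray}
\p_u\Big(\frac{r_u}{\Omega^2}\Big)=-\frac{2w_u^2}{r\Omega^2},\qquad
\p_v\Big(\frac{r_v}{\Omega^2}\Big)=-\frac{2w_v^2}{r\Omega^2}.
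\end{equation}
They imply
\begin{equation}\label{eq:mass}
m_u=-\frac{4r_vw_u^2}{\Omega^2}+\frac{r_uQ^2}{2r^2},\qquad
m_v=-\frac{4r_uw_v^2}{\Omega^2}+\frac{r_vQ^2}{2r^2}.
\end{equation}
On a null cone along which $r$ is strictly monotone we use $r$ as the parameter and write $\p_r$ for the derivative along the cone. Then~\eqref{eq:mass} reads
\begin{equation}\label{eq:mr}
\p_rm=A(\p_rw)^2+\frac{Q^2}{2r^2}.
\end{equation}

Static solutions have quotient metric $-AS^2dt^2+A^{-1}dr^2$, where
\[
m'=Aw'^2+\frac{Q^2}{2r^2},\qquad S'=\frac{2Sw'^2}r,\qquad (ASw')'=-\frac{Sf}{r^2}.
\]
By a \emph{static black hole} with horizon radius $r_h>0$ and mass $\bar M=m(\infty)<\infty$ we mean one of the following solutions, with $A(r_h)=0$ and $A>0$ on $(r_h,\infty)$:
\begin{itemize}
\item Schwarzschild: $w\equiv\pm1$ and $m\equiv\bar M$.
\item Reissner--Nordstr\"om: $w\equiv0$ and $m=\bar M-\frac1{2r}$ with $\bar M\ge1$. It is \emph{extremal} if $\bar M=1$, and then $r_h=1$.
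\item Colored: the solution is analytic across $r_h$, $A'(r_h)>0$, $|w|<1$, and $w\to\pm1$ as $r\to\infty$.
\end{itemize}

As in~\cite{DR05}, we pose smooth data $(r,\Omega,w)$, with $r,\Omega>0$ and satisfying~\eqref{eq:ray}, on an outgoing cone $\{u_0\}\times[v_0,\infty)$ and an ingoing cone $[u_0,u_1]\times\{v_0\}$. We assume:
\begin{itemize}
\item[(H1)] On the outgoing cone, $r_u<0<r_v$, $r\to\infty$, $m$ is bounded, and $\int^\infty r(\p_rw)^2\,dr<\infty$.
\item[(H2)] The sphere $(u_1,v_0)$ is trapped or marginally trapped: $r_v(u_1,v_0)\le0$.
\end{itemize}
Condition (H1) expresses asymptotic flatness and the absence of anti--trapped spheres. If a trapped sphere appears anywhere in the evolution, then (H2) is arranged by moving the ingoing cone so that it passes through this sphere.

By Proposition~\ref{p:ext} below, the development contains a region $\cD=[u_0,u_+]\times[v_0,\infty)$ in which $r\to\infty$ along each cone $u<u_+$, while $r$ increases to a finite limit $r_+$ along the \emph{event horizon} $u=u_+$. The Bondi mass $M(u)=\lim_{v\to\infty}m(u,v)$ decreases to a limit $M_f$ as $u\uparrow u_+$. In this setting the final state conjecture takes the following form.

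\begin{conj}[Soliton resolution]
For all data satisfying \textup{(H1)} and \textup{(H2)}, the solution converges in the exterior to a static black hole of mass $M_f$.
\end{conj}

We prove the conjecture.

\begin{thm}[Main Theorem]\label{t:main}
Assume \textup{(H1)} and \textup{(H2)}. There is a static black hole $(\bar w,\bar m)$, with horizon radius $r_h$ and mass $\bar M$, with the following properties.
\begin{itemize}
\item[(a)] $M_f=\bar M$. For every $R>r_h$, on the outgoing cones as $u\uparrow u_+$,
\[
\sup_{r\ge R}|m-\bar m|+\int_R^\infty\Big(|\p_r(w-\bar w)|^2+\frac{|w-\bar w|^2}{r^2}\Big)dr\longrightarrow0 .
\]
\item[(b)] If the limit is not extremal Reissner--Nordstr\"om, then $r_h=r_+$ and the convergence holds up to the event horizon. That is, for every $R>r_+$ and $I_v=[r(u_+,v),R]$, on the ingoing cones as $v\to\infty$,
\[
\|w-\bar w\|_{H^1(I_v)}+\|m-\bar m\|_{L^\infty(I_v)}\longrightarrow0 .
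\]
\item[(c)] The limit can be extremal only if $M_f=1$ and $r_+\le1$. In particular, \textup{(b)} applies whenever the sphere in \textup{(H2)} has radius greater than $1$.
\end{itemize}
\end{thm}

\begin{rem}
In Bondi coordinates normalized at infinity, the quotient metric is $-A\Gamma^2d\hat u^2-2\Gamma\,d\hat u\,dr$ with $\Gamma=\exp(-\int_r^\infty2r^{-1}(\p_rw)^2dr)$. So (a) includes the uniform convergence of the metric coefficients on $r\ge R$. In (b), $\bar w$ and $\bar m$ are continued analytically across $r_h$.
\end{rem}

\begin{rem}
No static black hole can be removed from the list, since each arises from data satisfying (H1) and (H2), with the ingoing cone ending on its horizon. We obtain no rates, and we do not prove that Schwarzschild is the generic limit. In the extremal case we do not know whether $r_+<1$ can occur. Solutions without trapped spheres, and connections with an electric part, are not treated.
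\end{rem}

\begin{rem}
The closest precursors of our rigidity statement concern exactly non--expanding horizons. Friedrich, R\'acz and Wald~\cite{FRW} obtain a Killing field from data on a bifurcate horizon. Dafermos~\cite{Daf03} proved that time--periodic spherically symmetric black holes are static for several matter models. We use an approximate version of this mechanism: every late sphere of bounded radius on which $A$ is small behaves like a bifurcation sphere. This needs neither periodicity nor a lower bound on the surface gravity.
\end{rem}

\subsection{Outline of the paper}
In Section~\ref{s:static} we write~\eqref{eq:eym} as a semilinear system without derivative terms and study its static solutions. We classify those that can occur outside a horizon, and we show that they form no continuous family of fixed horizon radius. This substitutes for the uniqueness theorem of~\cite{LR}.

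Section~\ref{s:est} constructs $\cD$ and proves the flux and stability estimates in the wedge outside a sphere.

Section~\ref{s:rig} contains the rigidity statement and the proof of Theorem~\ref{t:main}, in three steps. We first obtain a limit along the horizon, and then convergence for bounded $r$. The extremal case requires a separate argument here, based on a linear estimate proved in Appendix~\ref{a:R}. Finally we show that no energy lingers at large radii.

\section{Static Einstein--Yang--Mills Black Holes}\label{s:static}

It is convenient to use null coordinates $U,V$ which both increase outward, so that the quotient metric is $4\Lambda\,dU\,dV$ and $A=r_Ur_V/\Lambda$. Set
\[
X=(s,\sigma,w)=(r^2,\log r\Lambda,w),\qquad G(s,w)=s^{-1/2}-Q^2s^{-3/2}.
\]
Then~\eqref{eq:eym} becomes
\begin{equation}\label{eq:X}
X_{UV}=F(X):=e^\sigma\big(2G,\ 2G_s,\ -\tfrac14G_w\big),
\end{equation}
and $F$ is real analytic on $(0,\infty)\times\R^2$. The second constraint in~\eqref{eq:ray} says that $s_{VV}-s_V\sigma_V+4w_V^2=0$. By~\eqref{eq:X} the left side is independent of $U$, so this constraint propagates. The same is true of the first.

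Given $r_h>0$ and $w_h\in\R$, the solution of~\eqref{eq:X} which equals $(r_h^2,\log r_h,w_h)$ on both axes is $\bar X(UV)$, where
\begin{equation}\label{eq:Xbar}
(\rho\bar X')'=F(\bar X),\qquad \bar X(0)=(r_h^2,\log r_h,w_h).
\end{equation}
A contraction argument for $\bar X(\rho)=\bar X(0)-\rho\int_0^1F(\bar X(t\rho))\log t\,dt$ in a space of holomorphic functions solves~\eqref{eq:Xbar} near $\rho=0$. The solution extends to a maximal interval $[0,\rho_{\max})$ and is analytic in $(\rho,r_h,w_h)$. It satisfies the constraints, and it is static with $t=\log(V/U)$. In this section we drop the bars on its components, and a prime denotes $d/d\rho$.

\begin{thm}\label{t:static}
Fix $r_h>0$.
\begin{itemize}
\item[(a)] Suppose that $r'\ge0$ on $[0,\rho_{\max})$. Then $m$ is bounded if and only if $|w|\le1$. In that case one of the following holds.
\begin{itemize}
\item[(i)] $r\equiv1$, $w\equiv0$ and $\Lambda=(1-\rho)^{-2}$.
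\item[(ii)] $r'>0$, $r\to\infty$, and the solution is a non--extremal static black hole.
\item[(iii)] $r'>0$, $(r,w,m)\to(1,0,\frac12)$, and $w$ has infinitely many zeros.
\end{itemize}
\item[(b)] The set $\cA(r_h)$ of those $w_h$ for which $r'\ge0$ and $|w|\le1$ on $[0,\rho_{\max})$ has empty interior.
\end{itemize}
\end{thm}

Solution (i) is the Bertotti--Robinson spacetime $AdS_2\times\mathbb S^2$, and (iii) ends in an infinite throat. Part (a) is essentially contained in the classification of Breitenlohner, Forg\'acs and Maison~\cite{BFM}, whose variables we use. We give a proof because its estimates are needed for (b).

\subsection{Asymptotics of static solutions}
Let $B=\sqrt{\rho\Lambda}$ and $\tau=\int_0^\rho B(r\rho)^{-1}d\rho$, and let a dot denote $d/d\tau$. Put
\[
z=1/r,\qquad N=\dot r/r,\qquad k=(\log rB)^{\textstyle\cdot}.
\]
Then $A=N^2$ and $r'/\Lambda=N/B$, and
\[
(\rho\p_\rho)^2=(B/r)^2\big(\p_\tau^2+(k-2N)\p_\tau\big).
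\]
The equation for $r^2$ and the constraint become
\begin{equation}\label{eq:con}
\dot N+kN=1-z^2Q^2,\qquad B\,(N/B)^{\textstyle\cdot}=\dot N-kN+N^2=-2z^2\dot w^2 .
\end{equation}
Combining these with the other two equations in~\eqref{eq:Xbar} gives
\begin{equation}\label{eq:ds}
\begin{aligned}
\dot z&=-zN,& \dot N&=\tfrac12(1-N^2-z^2Q^2)-z^2\dot w^2,\\
\dot k&=1-k^2+2z^2\dot w^2,\quad& \ddot w&=(2N-k)\dot w-f .
\end{aligned}
\end{equation}
With $H=\frac12\dot w^2-\frac14Q^2$ we have
\begin{equation}\label{eq:H}
\dot H=(2N-k)\dot w^2,\qquad \dot m=zN(\dot w^2+\tfrac12Q^2).
\end{equation}
Since $k\to+\infty$ as $\tau\to0$, we have $k>1$ throughout, and hence
\begin{equation}\label{eq:k}
\dot k\le-2(k-1)+2z^2\dot w^2 .
\end{equation}
In the variables $(z,N,k,w,\dot w)$, system~\eqref{eq:ds} has the equilibria
\[
P_\pm=(0,1,1,\pm1,0),\qquad P_0=(1,0,1,0,0).
\]
Their eigenvalues are $\{2,-1,-1,-1,-2\}$ and $\{1,-1,-2,\frac{-1\pm i\sqrt3}2\}$ respectively.

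Finally, $(\rho w')'=\Lambda r^{-2}w(w^2-1)$. If $|w|>1$ somewhere, there is a point where $|w|>1$ and $\rho ww'\ge0$, and after that point both $|w|$ and $|\rho w'|$ increase. Thus
\begin{equation}\label{eq:esc}
\sup|w|>1\ \Longrightarrow\ \liminf_{\rho\to\rho_{\max}}|w|>1\ \text{ and }\ \liminf_{\rho\to\rho_{\max}}|\rho w'|>0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:static}\textup{(a)}]
The function $r'/\Lambda$ is nonnegative and nonincreasing. If it vanishes at some point, then by~\eqref{eq:con} $r$ and $w$ are constant from there on, hence everywhere by analyticity. Then $Q^2=r^2$ and $f=0$, which is case (i).

Assume from now on that $r'>0$. Then $m\ge r_h/2$, so $0<N<1$ for $\tau>0$. The equation for $N$ gives, on every interval $I$,
\begin{equation}\label{eq:unif}
\int_Iz^2(\dot w^2+\tfrac12Q^2)\,d\tau\le1+\tfrac12|I|.
\end{equation}
Suppose that $\tau$ stayed bounded as $\rho\to\rho_{\max}$. Then $r$ would be bounded, hence so would $w$ and $k$ by~\eqref{eq:unif} and~\eqref{eq:k}, and then $\log B$ and $\log\rho$. This contradicts maximality. So $\tau\to\infty$.

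\emph{Case 1: $r$ is bounded.} Then $m\le r/2$ is bounded. By~\eqref{eq:unif}, \eqref{eq:k} and the equation for $w$, the functions $w$, $k$ and $\dot w$ are bounded for $\tau\ge1$. So $N$ is Lipschitz and integrable, and $N\to0$. Eventually $k-2N\ge\frac12$, and~\eqref{eq:H} gives $\dot w\in L^2$. Hence $\dot w\to0$ and $k\to1$. Integrating~\eqref{eq:ds} over unit intervals gives $f\to0$ and $z^2Q^2\to1$. Therefore the orbit tends to $P_0$, and $|w|\le1$ by~\eqref{eq:esc}.

Here $w\not\equiv0$, because $r_h<1$ and $r_hr'(0)=1-Q(w_h)^2/r_h^2>0$. For large $\tau$, wherever $w\neq0$, the function $\phi=\dot w/w$ satisfies
\[
\dot\phi=-\phi^2-(1+o(1))\phi-1+o(1)\le-\tfrac14(1+\phi^2).
\]
So $w$ has infinitely many zeros. This is case (iii).

\emph{Case 2: $r\to\infty$.} Suppose that $m$ is bounded. Then $N\to1$. By~\eqref{eq:con} and~\eqref{eq:H}, $|(\log(N/B))^{\textstyle\cdot}|\le2z\dot m/N^2$, so $B$ has a finite positive limit. If $\sup|w|>1$, then~\eqref{eq:esc} gives $|\dot w|\gtrsim r$ and so $\dot m\gtrsim r$, which is impossible. Hence $|w|\le1$.

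Conversely, suppose that $|w|\le1$. Since $2N-k\le1$ and $|f|\le1$, the function $e^{-\tau}(|\dot w|+1)$ is nonincreasing. Every unit interval contains a point where $|\dot w|\le2$. Consequently
\begin{equation}\label{eq:8}
|\dot w|\le8,\qquad dm/dr\le65\,r^{-2}\qquad\text{for }\tau\ge2,
\end{equation}
and $m$ is bounded.

Under these equivalent conditions $N\to1$ and $k\to1$. So $H$ is bounded and eventually nondecreasing. As in Case 1, $\dot w\to0$ and $f\to0$. If $w\to0$, then $H$ increases to its minimum value $-\frac14$, which forces $w\equiv0$. This is Reissner--Nordstr\"om, and $r'(0)>0$ gives $r_h>1$. Otherwise the orbit tends to $P_\pm$, and the solution is Schwarzschild or colored. This is case (ii).
\end{proof}

\subsection{Absence of continuous families}
The set $\cA=\cA(r_h)\subset[-1,1]$ is symmetric, and it is closed by continuous dependence. Write $\cA\setminus\{0\}=\cA_\infty\cup\cA_0$, according to whether the orbit tends to $P_\pm$ or to $P_0$. Within $\cA\setminus\{0\}$, the set $\cA_\infty$ is characterized by $\sup r>1$, so it is relatively open.

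\begin{lem}\label{l:loc}
Let $j\in\{0,\infty\}$ and $b\in\cA_j$. Then $b$ is either an isolated point or an interior point of $\cA_j$. On $\cA_\infty$ the number of zeros of $w$ is finite and locally constant.
\end{lem}

\begin{proof}
Let $P$ be the limit of the orbit with parameter $b$, and let $\e>0$ be small. Choose $\rho_1$ so that, for all $w_h$ near $b$, the orbit at $\rho_1$ is within $\e$ of $P$ and $\tau_1=\tau(\rho_1)\ge2$. We claim that if also $w_h\in\cA_j$, then the orbit stays within $o(1)$ of $P$ for $\tau\ge\tau_1$, where $o(1)\to0$ as $\e\to0$.

Let $j=\infty$. Then $z\le\e$ for $\tau\ge\tau_1$, and~\eqref{eq:8} and~\eqref{eq:k} give $1-N^2=2mz=O(\e)$ and $k-1=O(\e)$. Thus $2N-k\ge\frac12$, and $H$ increases from $O(\e^2)$ to $0$. So $\int_{\tau_1}^\infty\dot w^2=O(\e^2)$. As $\ddot w$ is bounded, $\dot w$ is uniformly small, and so is $Q^2=2\dot w^2-4H$.

Let $j=0$. Then $1-O(\e)\le r\le1$, so $\int_{\tau_1}^\infty N=O(\e)$. Since $(N^2)^{\textstyle\cdot}\le N$, we get $N^2=O(\e)$. Hence $H$ decreases, and $\frac14(w^2+\dot w^2)\le H+\frac14=O(\e^2)$. Then $k-1=O(\e)$ by~\eqref{eq:k}. This proves the claim.

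The zeros of $w$ are simple, so the claim gives the last assertion of the lemma. By the stable manifold theorem for analytic vector fields, the local stable manifold of $P$ is an analytic hypersurface which contains every forward orbit staying close to $P$. Therefore, near $b$, the set $\cA_j$ is contained in the set $Z$ of parameters whose orbit lies on this hypersurface at $\rho_1$. The set $Z$ is the zero set of an analytic function of $w_h$.

Conversely, if $w_h\in Z$, then the orbit tends to $P$. Hence $|w|\le1$ by~\eqref{eq:esc}. Moreover the nonincreasing function $N/B$ has a nonnegative limit, because $N\to1$ at $P_\pm$, while $N\to0$ and $B\to\infty$ at $P_0$. So $r'\ge0$ and $w_h\in\cA_j$. Thus $\cA_j=Z$ near $b$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:static}\textup{(b)}]
Suppose that $\cA$ contains an open interval $I$. By symmetry we may take $I\subset(0,1)$.

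If $I$ meets $\cA_\infty$, then the interior of $\cA_\infty$ has a component $(a,b)\subset(0,1)$. We have $b\in\cA$, and $b\notin\cA_\infty$ by Lemma~\ref{l:loc}. So $b\in\cA_0$, and the corresponding $w$ has infinitely many simple zeros. The number of zeros is then unbounded on $(a,b)$, whereas it is constant there.

Hence $I\subset\cA_0$. Let $(a,b)$ be the component of the interior of $\cA_0$ which contains $I$. Since $\cA_\infty$ is relatively open, $b\in\cA_0$. This contradicts Lemma~\ref{l:loc}.
\end{proof}

\section{Exterior Estimates}\label{s:est}

\subsection{The exterior region}
The following structure is familiar from~\cite{Daf05}. We verify it for the present system. Let $M_*$ be the supremum of $|m|$ on the initial cones.

\begin{prop}\label{p:ext}
There is $u_+\in(u_0,u_1]$ such that the solution is smooth on $\cD=[u_0,u_+]\times[v_0,\infty)$, and
\[
r_u<0\le r_v,\qquad m_u\le0\le m_v,\qquad |m|\le M_*,\qquad r\ge r(u_1,v_0)\quad\text{in }\cD .
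\]
For $u<u_+$ we have $r_v>0$, and $r\to\infty$ as $v\to\infty$. On $u=u_+$ the radius is bounded.
\end{prop}

\begin{proof}
Picard iteration for~\eqref{eq:X}, with $(U,V)=(-u,v)$, gives a maximal development. The solution continues as long as $X$ stays in a compact subset of $(0,\infty)\times\R^2$. By~\eqref{eq:ray} and (H1), $r_u<0$ everywhere, and $\Omega^2/|r_u|$ is nonincreasing in $u$.

Consider a bounded past subset of the development on which $r_v\ge0$. There~\eqref{eq:mass} gives the stated inequalities, and $r$ lies in a compact subset of $(0,\infty)$. Along ingoing segments,
\[
\int|F(X)|\,du\lesssim\int\Omega^2(1+Q^2)\,du\lesssim\int(|r_u|+|m_u|)\,du\lesssim1 .
\]
So $X_v$ and $X$ are bounded, and the solution extends to the closure of this set.

Let $u_+$ be the supremum of those $u$ for which the development contains $[u_0,u]\times[v_0,\infty)$ and $r\to\infty$ on every outgoing cone in this set. On these cones $r_v>0$ by~\eqref{eq:ray}. Hence the solution extends to $u=u_+$, with $r_v\ge0$.

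Suppose that $r$ is unbounded on $u=u_+$. Then $r_v>0$ there, so $u_+<u_1$. Choose $v_1$ with $r(u_+,v_1)>4M_*$. For small $\e$, the solution exists on $[u_+,u_++\e]\times[v_0,v_1]$, with $r_v>0$ and $r(\cdot,v_1)>4M_*$. For $v\ge v_1$ in this strip we have $\frac12\le A\le\frac32$ as long as $r_v\ge0$. So $r_v$ stays positive and the solution exists for all $v$. In this part of the strip
\[
\big|\p_u\log(\Omega^2/|r_u|)\big|\le\frac{2|m_u|}{rA},
\]
and therefore $r_v=A\Omega^2/(4|r_u|)\gtrsim r_v(u_+,v)$. Thus $r\to\infty$ on every cone of the strip, contrary to the definition of $u_+$. So $r$ is bounded on $u=u_+$, and in particular $u_+>u_0$.
\end{proof}

We shall use without comment that $u\to u_+$ along any sequence in $\cD$ on which $v\to\infty$ and $r$ is bounded.

\subsection{Flux and stability estimates in a wedge}
The \emph{wedge} of $p=(u_p,v_p)\in\cD$ is the set $\{u_0\le u\le u_p,\ v\ge v_p\}$. It is the analogue of the exterior cone $\{r\ge R+|t|\}$ in~\cite{LR}. \emph{Wedge coordinates} at $p$ are
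\[
U=\alpha\int_u^{u_p}\Omega^2(u',v_p)\,du',\qquad V=\beta\int_{v_p}^v\Omega^2(u_p,v')\,dv',
\]
where $\alpha,\beta>0$ and $4\alpha\beta\,\Omega^2(p)=1$. In these coordinates~\eqref{eq:X} holds, $r_U>0$, $r_V\ge0$, and $\Lambda=1$ on both axes. They are unique up to a boost $(U,V)\mapsto(\lambda U,V/\lambda)$.

On the axes the constraints read $r_{UU}=-2w_U^2/r$ and $r_{VV}=-2w_V^2/r$. So $r$ is concave on each axis, and
\begin{equation}\label{eq:flux}
\begin{gathered}
\int_{V=0}\frac{2w_U^2}r\,dU\le r_U(p),\qquad\int_{U=0}\frac{2w_V^2}r\,dV\le r_V(p),\\
r_U(p)\,r_V(p)=A(p).
\end{gathered}
\end{equation}
This is our exterior energy estimate. If $A(p)$ is small, then in a suitable frame almost no radiation crosses either boundary of the wedge.

\begin{lem}[Stability]\label{l:stab}
Let $\bar X$ be a smooth solution of~\eqref{eq:X} on $[0,a]^2$. For each $\eta>0$ there is $\eta'>0$ with the following property. If $X$ solves~\eqref{eq:X} on $[0,a']^2$, where $a'\le a$, and $|X-\bar X|\le\eta'$ on the axes, then $|X-\bar X|\le\eta$ on $[0,a']^2$.

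Moreover, let $X_n$ be solutions on $[0,a]^2$ such that, on the axes, $X_n\to\bar X$ uniformly, $r_n\to\bar r$ in $C^1$ and $w_n\to\bar w$ in $H^1$. Then $X_n$, $\p_Ur_n$, $\p_Vr_n$ and $m_n$ converge uniformly on the square, and $w_n\to\bar w$ in $H^1$ on each side of the square.
\end{lem}

\begin{proof}
We have $X(U,V)=X(U,0)+X(0,V)-X(0,0)+\int_0^U\!\int_0^VF(X)$, and $F$ is Lipschitz near the range of $\bar X$. Gronwall's inequality in $U$ for $\sup_V|X-\bar X|$, with a continuity argument, gives the first claim. The second follows from $X_U(U,V)=X_U(U,0)+\int_0^VF(X)\,dV$, the analogous formula for $X_V$, and $m=\frac r2(1-r_Ur_V/\Lambda)$.
\end{proof}

We refer to the convergence in the second part as \emph{strong convergence} on the square.

\begin{lem}\label{l:hor}
In every wedge, $V$ ranges over $[0,\infty)$. Along the event horizon, $A\to0$ as $v\to\infty$.
\end{lem}

\begin{proof}
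If $u_p<u_+$, then $r\to\infty$ on $U=0$ while $r_V\le r_V(p)$, so $V$ is unbounded. Let $u_p=u_+$, and suppose that $V$ ranges over a bounded interval $[0,V_*)$. By~\eqref{eq:flux}, $X(0,V)$ stays in a compact subset of $(0,\infty)\times\R^2$. The integral equation then shows that $X$ is bounded on $[0,U_0]\times[0,V_*)$ for small $U_0>0$. But $r\to\infty$ along $U=U_0$, a contradiction.

Along the horizon $r$ and $m$ are monotone and bounded, so $A$ has a limit. Also $r_V\to0$, since $r$ is concave and bounded. If the limit of $A$ were positive, then $-(\log r_V)_V\le2m_V/(rA)$ would be integrable at infinity, and $r_V$ would not tend to zero.
\end{proof}

\section{Compactness and Rigidity}\label{s:rig}

\subsection{Rigidity}
We first show that a wedge whose boundary fluxes vanish in the limit is static.

\begin{prop}\label{p:rig}
Let $p_n\in\cD$ satisfy $v(p_n)\to\infty$, $r(p_n)\to r_h\in(0,\infty)$ and $A(p_n)\to0$. Choose wedge coordinates in which $r_U(p_n)\to0$ and $r_V(p_n)\to0$. Then $w(p_n)$ is bounded. If $w(p_n)\to w_h$, then $w_h\in\cA(r_h)$, and the solution converges strongly on $[0,a]^2$ to $\bar X(UV)$ whenever $a^2<\rho_{\max}$. Here $\bar X$ is given by~\eqref{eq:Xbar}.
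\end{prop}

\begin{proof}
Such coordinates exist by the last identity in~\eqref{eq:flux}. Since $r(u_0,v(p_n))\to\infty$ and $r_U\le r_U(p_n)$ on $V=0$, the range of $U$ tends to infinity. By Lemma~\ref{l:hor}, any fixed square lies in the wedge for large $n$. On its two axes, concavity and~\eqref{eq:flux} give $r\to r_h$ in $C^1$ and $w-w(p_n)\to0$ in $H^1$. Also $\sigma=\log r$ there.

Suppose that $w_n=|w(p_n)|\to\infty$ along a subsequence. Consider the square $[0,\e w_n^{-2}]^2$. As long as $X$ stays within a small fixed distance of $X(p_n)$, we have $|F(X)|\lesssim w_n^4$, and so $|X-X(p_n)|\le o(1)+C\e^2$. For small fixed $\e$ this closes a continuity argument on the whole square. There $(r^2)_{UV}\le-cw_n^4$ with $c>0$. At the outer corner we get $r^2-r(p_n)^2\le o(1)-c\e^2<0$, contrary to $r_U,r_V\ge0$.

If $w(p_n)\to w_h$, then Lemma~\ref{l:stab} gives the strong convergence. The limit inherits $\bar r'\ge0$ and $|\bar m|\le M_*$ on $[0,\rho_{\max})$. So $w_h\in\cA(r_h)$ by Theorem~\ref{t:static}(a).
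\end{proof}

\subsection{Step 1}
We identify the limit seen from the horizon. By Lemma~\ref{l:hor} and Proposition~\ref{p:rig}, $w(u_+,v)$ is bounded, and its limit points as $v\to\infty$ lie in $\cA(r_+)$. They form an interval. By Theorem~\ref{t:static}(b),
\[
w(u_+,v)\to w_h\in\cA(r_+).
\]
Let $\bar X$ be the solution of~\eqref{eq:Xbar} with parameters $(r_+,w_h)$.

We say that the solution \emph{converges locally} to $(\bar w,\bar m)$ on an interval $J$ of radii if, on each compact subinterval of $J$, $w\to\bar w$ in $H^1$ and $m\to\bar m$ uniformly as functions of $r$. This is required both on the outgoing cones as $u\uparrow u_+$ and on the ingoing cones as $v\to\infty$.

\begin{lem}\label{l:conv}
If $\bar X$ is of type \textup{(ii)} or \textup{(iii)}, then the solution converges locally to it on $(r_+,\sup\bar r)$. On the ingoing cones the convergence holds on $[r(u_+,v),R]$ for each $R\in(r_+,\sup\bar r)$.
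\end{lem}

\begin{proof}
At $p=(u_+,v_p)$ take the wedge coordinates with $r_U(p)=\sqrt{A(p)}+e^{-v_p}$. They depend continuously on $v_p$. Choose $a$ with $\bar r(a^2)>R$. By Proposition~\ref{p:rig} we have strong convergence on $[0,a]^2$ as $v_p\to\infty$. Since $\bar r'>0$ on $[0,a^2]$, we may change to the parameter $r$ on the outer sides $V=a$ and $U=a$. This gives the asserted convergence along these sides.

It remains to see that the outer sides exhaust all late cones. The side $V=a$ lies on the cone $v=\hat v(v_p)$, where $\hat v$ is continuous and $\hat v(v_p)>v_p$. The side $U=a$ lies on the cone $u=\hat u(v_p)<u_+$, where $\hat u$ is continuous and tends to $u_+$. By the intermediate value theorem, every large $v$ and every $u$ near $u_+$ is attained. The corresponding $v_p$ tends to infinity as $v\to\infty$ or $u\uparrow u_+$.
\end{proof}

\subsection{Step 2}
The aim of this step is the following statement.

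\begin{prop}\label{p:local}
If $\bar X$ is of type \textup{(ii)}, the solution converges locally to it on $(r_+,\infty)$. If $\bar X$ is of type \textup{(i)} or \textup{(iii)}, then $r_+\le1$, and the solution converges locally on $(1,\infty)$ to extremal Reissner--Nordstr\"om.
\end{prop}

The first case is Lemma~\ref{l:conv}. For the rest of this step assume that $\bar X$ is of type (i) or (iii), so that $r_+\le1$. The limit seen from the horizon never passes beyond $r=1$, and we must cross a throat whose length tends to infinity. Set $Y=r^2-1$.

\begin{lem}\label{l:throat}
If $v(q_n)\to\infty$ and $r(q_n)\to1$, then $A(q_n)\to0$ and $w(q_n)\to0$.
\end{lem}

\begin{proof}
In case (i), $(r,w,m)\to(1,0,\frac12)$ along the horizon. In case (iii), $(\bar w,\bar m)\to(0,\frac12)$ as $r\uparrow1$, and Lemma~\ref{l:conv} applies. Since $m$ increases with $r$ on ingoing cones, in both cases $\liminf m(q_n)\ge\frac12$. As $A\ge0$, it follows that $A(q_n)\to0$.

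In both cases there are also points $q_n'$, on the same ingoing cone as $q_n$, with $r(q_n')\to1$ and $w(q_n')\to0$. Suppose that $|w(q_n)|\ge\eta>0$ along a subsequence. Then, for large $n$, $|w|$ takes any given value in $(0,\eta)$ between $q_n'$ and $q_n$. Applying the first paragraph and Proposition~\ref{p:rig} to those points gives $(0,\eta)\subset\cA(1)$. This contradicts Theorem~\ref{t:static}(b).
\end{proof}

For $y>0$ define
\[
W(y)=\lim_{v_1\to\infty}\ \sup\{|w|:\ v\ge v_1,\ 0\le Y\le y\}.
\]
By Lemma~\ref{l:throat}, $W(y)\to0$ as $y\to0$. We will show that $W(y)\lesssim y^{1/2}$, and that a nonzero $W$ cannot decay this fast.

Let $C_0$ be the absolute constant of Lemma~\ref{l:R}. Fix $\theta\in(0,\frac18]$ with $4C_0^2\theta<1$, and put $c=\frac12e^{-4/\theta}$. We apply Lemma~\ref{l:stab} to the Bertotti--Robinson solution on $[0,\sqrt{1-c}]^2$. It allows us to fix $\delta\in(0,1)$ with the following property. If a square $[0,a]^2$ in wedge coordinates has $a^2\le1-c$, lies in $\{0\le Y\le\delta\}$, and has $v_p$ sufficiently large, then on this square
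\begin{equation}\label{eq:BR}
|w|\le1,\qquad \frac12\le\frac{\Lambda(1-UV)^2}{r^2}\le2,\qquad
\Big|\frac{\Lambda Q}{r^2}-\frac1{(1-UV)^2}\Big|\le\frac1{2C_0}.
\end{equation}
We shall use the equations
\begin{equation}\label{eq:Y}
Y_{UV}=\frac{2\Lambda}{r^2}(Y+2w^2-w^4),\qquad w_{UV}=-\frac{\Lambda Q}{r^2}\,w .
\end{equation}

\begin{lem}\label{l:rect}
Let $v(q_n)\to\infty$, $Y(q_n)\le\delta$ and $\inf_nY(q_n)>0$. For large $n$ there are points $p_n$ with $v(p_n)\to\infty$, and wedge coordinates at $p_n$ in which $q_n=(a,a)$, such that
\[
a^2<1-c,\qquad Y(p_n)>0,\qquad Y(a,0)=Y(0,a)=\theta\,Y(q_n).
\]
\end{lem}

\begin{proof}
Write $q=q_n=(u_q,v_q)$. For $t\in[\theta,1)$ define $u'>u_q$ and $v'<v_q$ by
\[
Y(u',v_q)=Y(u_q,v')=tY(q),
\]
and let $p=(u',v')$. Recall that $Y\le0$ on the horizon and that $u_q\to u_+$. So these points exist for large $n$, and $v'\to\infty$ uniformly in $t$. They depend continuously on $t$, and $Y(p)>0$ for $t$ near $1$. Choose the boost at $p$ so that $q=(a,a)$. It suffices to show that, for large $n$, $Y(p)\ge0$ implies both $a^2<1-c$ and $Y(p)>0$. So assume $Y(p)\ge0$. Then $0\le Y\le Y(q)$ on $[0,a]^2$.

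Suppose that $a^2\ge1-c$. A boost takes $[0,a]\times[0,(1-c)/a]$ to the square $[0,a']^2$ with $a'^2=1-c$, on which~\eqref{eq:BR} holds. Since $r$ is concave on $V=0$ and nondecreasing in $V$, we have $Y\ge\frac\theta3Y(q)$ for $U\ge a'/2$. Integrating~\eqref{eq:Y} gives
\[
Y(q)\ge\frac\theta3Y(q)\int_{a'/2}^{a'}\!\int_0^{a'}\frac{dV\,dU}{(1-UV)^2}
\ge\frac\theta3Y(q)\log\frac1{2c}=\frac43Y(q),
\]
which is absurd. Thus $a^2<1-c$.

If $Y(p)=0$, concavity gives
\[
(r(a,0)-1)(r(0,a)-1)\le a^2r_U(p)r_V(p)\le A(p).
\]
The left side is bounded below independently of $n$ and $t$. The right side tends to zero by Lemma~\ref{l:throat}. So $Y(p)>0$ for large $n$.
\end{proof}

\begin{lem}\label{l:W}
$W(\delta)=0$.
\end{lem}

\begin{proof}
We prove that, for $0<y\le\delta$,
\begin{equation}\label{eq:two}
W(y)\le2C_0W(\theta y),\qquad W(y)\le W(y/2)+C\sqrt y .
\end{equation}
The second inequality and $W(0+)=0$ give $W(y)\lesssim\sqrt y$. The first then gives $W(\delta)\le(2C_0)^jW(\theta^j\delta)\lesssim(2C_0\sqrt\theta)^j\to0$.

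We may assume $W(y)>0$. Take $q_n$ with $v(q_n)\to\infty$, $0\le Y(q_n)\le y$ and $|w(q_n)|\to W(y)$. By Lemma~\ref{l:throat}, $Y(q_n)$ stays away from zero. We work on the square of Lemma~\ref{l:rect} and drop the index $n$. On its axes $0\le Y\le\theta y$. By~\eqref{eq:BR}, \eqref{eq:Y} and Lemma~\ref{l:R},
\[
\sup_{[0,a]^2}|w|\le C_0\sup_{\rm axes}|w|+\tfrac12\sup_{[0,a]^2}|w| .
\]
This proves the first inequality in~\eqref{eq:two}.

For the second, note that $\Lambda\simeq1$ on the square, with constants depending only on $c$. Since $r_V/\Lambda$ is nonincreasing in $V$, the constraint gives
\begin{equation}\label{eq:dy}
\int_V^aw_V^2(U,V')\,dV'\lesssim r_V(U,V)\lesssim\frac{Y(q)}V .
\end{equation}
The same holds with $U$ and $V$ exchanged. Applying Cauchy--Schwarz on dyadic intervals, we get
\begin{equation}\label{eq:osc}
|w(U,V)-w(q)|\lesssim\sqrt{Y(q)}\,\log\frac{4a^2}{UV}.
\end{equation}
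Integrating~\eqref{eq:Y} over $[a/2,a]^2$ and using~\eqref{eq:osc} and $a<1$, we find $a^2w(q)^2\lesssim Y(q)$. Now integrate~\eqref{eq:Y} over $[0,ba]^2$, where $0<b<1$:
\[
Y(ba,ba)\le2\theta Y(q)+CY(q)\int_0^b\!\int_0^b\log^2\frac4{x_1x_2}\,dx_1\,dx_2 .
\]
For a small constant $b$, independent of $n$ and $y$, the right side is at most $Y(q)/2$. By~\eqref{eq:osc}, $|w(q)|\le|w(ba,ba)|+C\sqrt y$. Letting $n\to\infty$ proves the second inequality.
\end{proof}

Next we rule out waves of small amplitude and high frequency. Let $\varpi=m+\frac1{2r}$.

\begin{lem}\label{l:varpi}
$\varpi\to1$ uniformly on $\{0\le Y\le\delta\}$ as $v\to\infty$.
\end{lem}

\begin{proof}
By~\eqref{eq:mass},
\begin{equation}\label{eq:vp}
\varpi_U=\frac{r_V}\Lambda w_U^2-\frac{(1-Q^2)r_U}{2r^2}.
\end{equation}
By Lemma~\ref{l:W}, the last term contributes $o(1)$ on any late ingoing segment in $\{0\le Y\le\delta\}$. On $Y=0$ we have $\varpi\to1$ by Lemma~\ref{l:throat}. So $\varpi\ge1-o(1)$ in the region. Also $A\ge0$ gives $\varpi-1\le(r-1)^2/(2r)$. Define $E(y)$ as we defined $W(y)$, with $\varpi-1$ in place of $|w|$. Then $0\le E(y)\le y^2$.

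We claim that $E(y)\le3E(\theta y)$ for $y\le\delta$. If $E(y)>0$, a sequence $q_n$ realizing it has $Y(q_n)$ bounded away from zero, and we again use Lemma~\ref{l:rect}. By~\eqref{eq:Y} and Lemma~\ref{l:W}, $w_U(U,a)=w_U(U,0)+o(1)$ uniformly. By~\eqref{eq:dy}, $r_V(U,a)\lesssim1/a$. Since $r_V/\Lambda$ is nonincreasing in $V$, \eqref{eq:vp} yields
\begin{align*}
\varpi(a,a)-\varpi(0,a)&\le2\int_0^a\Big(\frac{r_V}\Lambda w_U^2\Big)(U,0)\,dU+o(1)\\
&=2\big(\varpi(a,0)-\varpi(0,0)\big)+o(1).
\end{align*}
This proves the claim. Hence $E(\delta)\le(3\theta^2)^j\delta^2\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:local}]
Let $R_1=\sqrt{1+\delta}$ and $\bar A(r)=(1-1/r)^2$. By Lemmas~\ref{l:W} and~\ref{l:varpi}, $w\to0$ and $A\to\bar A$ uniformly for $1\le r\le R_1$. By~\eqref{eq:mr}, $\int A(\p_rw)^2dr\to0$ on late null segments in this region. This gives local convergence on $(1,R_1]$.

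Fix $R_2\in(1,R_1)$, and let $R_0\in(1,R_2)$. Let $p$ move to the future along $r=R_0$, with wedge coordinates in which $r_U(p)=r_V(p)=\sqrt{A(p)}$. Put $\lambda=1-1/R_0$ and $a=(R_2-R_0)/\lambda$. On the axis $V=0$ we have $\p_r\log r_U=-2(\p_rw)^2/r$. Hence, on $0\le U\le a$, $r\to R_0+\lambda U$ in $C^1$ and $w\to0$ in $H^1$. The same holds on the other axis.

The limiting data are those of extremal Reissner--Nordstr\"om. With the tortoise coordinate $x(r)$, where $x'=1/\bar A$, this solution is given on the whole square $[0,a]^2$ by
\[
x(r)=x(R_0+\lambda U)+x(R_0+\lambda V)-x(R_0),\qquad \Lambda=r_Ur_V/\bar A(r),\qquad w=0 .
\]
Lemma~\ref{l:stab} gives strong convergence on the square. In the limit, the outer sides cover $R_2\le r\le R_3$, where $x(R_3)=2x(R_2)-x(R_0)$. As in Lemma~\ref{l:conv}, these sides exhaust all late cones. So we have local convergence on $(R_2,R_3)$. Finally, $x(R_0)\to-\infty$ as $R_0\downarrow1$, so $R_3$ can be made arbitrarily large.
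\end{proof}

\subsection{Step 3}
From now on $(\bar w,\bar m)$ denotes the static black hole of Proposition~\ref{p:local}, and $\bar M$ is its mass. The last step is a nonlinear version of the $r$--weighted estimate of Dafermos and Rodnianski~\cite{DR10}.

\begin{prop}\label{p:mass}
$M_f=\bar M$.
\end{prop}

\begin{proof}
For $u<u_+$ let $\gamma=\Omega^2/(4r_v)$ and $\psi=w_v/r_v$. By~\eqref{eq:eym} and~\eqref{eq:ray},
\begin{gather*}
r_u=-\gamma A,\qquad r_{uv}=-\frac{\gamma r_v}r\Big(1-A-\frac{Q^2}{r^2}\Big),\\
w_{uv}=\frac{\gamma r_vf}{r^2},\qquad\gamma_v=\frac{2\gamma r_v\psi^2}r .
\end{gather*}
Since $(Q^2)_v=-4fw_v$, we obtain
\begin{equation}\label{eq:rp}
\p_u\Big(\frac{rw_v^2}{r_v}\Big)+\p_v\Big(\frac{\gamma Q^2}{2r}\Big)
=-\gamma r_v\Big((2A-1)\psi^2+\frac{Q^2}{2r^2}\Big).
\end{equation}
The terms containing $Q^2\psi^2$ cancel, so no pointwise bound on $w$ is needed.

Fix $R>\max\{6M_*,\,r(u_0,v_0),\,r_+,\,1\}$. Write $\gamma_R(u)$, $m_R(u)$, $Q_R(u)$ for the values at $r=R$ on the cone $u$. For $r\ge R$ we have $A\ge\frac23$ and $\gamma\ge\gamma_R$, so the right side of~\eqref{eq:rp} is at most $-\frac12\gamma_Rm_v$. Integrate over $\{r\ge R,\ u\le u_2,\ v\le v_2\}$, where $u_2<u_+$. Discard the nonnegative boundary terms on the left and let $v_2\to\infty$. This gives
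\begin{equation}\label{eq:avg}
\int_{u_0}^{u_2}\gamma_R\Big(M(u)-m_R-\frac{Q_R^2}R\Big)du\le2\int_{u=u_0}r\psi^2\,dr .
\end{equation}
The right side is finite by (H1).

Next, $\int_{u_0}^{u_+}\gamma_R\,du=\infty$. Indeed, for large $v$ define $u_R(v)$ by $r(u_R(v),v)=R$. Since $\gamma$ increases with $v$,
\[
\int_{u_R(v)}^{u_+}\gamma_R\,du\ge\int_{u_R(v)}^{u_+}\gamma(u,v)\,du\ge\frac{R-r_+}{\sup_{\cD}A}>0,
\]
while $u_R(v)\to u_+$.

By Proposition~\ref{p:local}, the bracket in~\eqref{eq:avg} converges as $u\uparrow u_+$. Its limit must therefore be nonpositive. Since $|\bar w|\le1$ and $m_R\le M(u)$, we conclude that $0\le M_f-\bar m(R)\le1/R$. Now let $R\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
Proposition~\ref{p:local} provides the static black hole, and Proposition~\ref{p:mass} gives $M_f=\bar M$.

For (a), let $R'>\max\{R,6M_*\}$. On $[R,R']$ the convergence is that of Proposition~\ref{p:local}. On the part $r\ge R'$ of the cone $u$, both the oscillation of $m$ and $\frac12\int(\p_rw)^2dr$ are at most $M(u)-m_{R'}(u)$, by~\eqref{eq:mr}. As $u\uparrow u_+$ this tends to $\bar M-\bar m(R')$, which is small for large $R'$. The same number bounds the corresponding quantities for the static solution. This proves the convergence of $m$ and of $\p_rw$. The remaining term in (a) is controlled by Hardy's inequality,
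\[
\int_R^\infty\frac{h^2}{r^2}\,dr\lesssim\frac{h(R)^2}R+\int_R^\infty(\p_rh)^2\,dr,\qquad h=w-\bar w .
\]

The limit is non--extremal exactly when $\bar X$ is of type (ii). Then $r_h=r_+$, and (b) is Lemma~\ref{l:conv}. Otherwise $r_+\le1$ and $M_f=\bar M=1$. Since $r_+\ge r(u_1,v_0)$, this proves (c). \qed

\appendix
\section{A linear estimate on $AdS_2$}\label{a:R}

\begin{lem}\label{l:R}
There is an absolute constant $C_0$ such that, if $0<a<1$ and $w\in C^2([0,a]^2)$ solves $w_{UV}+(1-UV)^{-2}w=h$, then
\[
\sup_{[0,a]^2}|w|\le C_0\Big(\sup_{\rm axes}|w|+\sup_{[0,a]^2}|h|\Big).
\]
\end{lem}

\begin{proof}
We use Riemann's method. Let $J$ be the solution of the Legendre equation $(\xi(1+\xi)J')'+J=0$ which is regular at $0$, with $J(0)=1$. The exponents at infinity are $\frac{-1\pm i\sqrt3}2$. So $J$ is bounded on $[0,\infty)$, and $J'=O(\xi^{-3/2})$ is integrable.

Fix $(U',V')\in[0,a]^2$. On $[0,U']\times[0,V']$ put
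\[
\cR(U,V)=J(\xi),\qquad\xi=\frac{(U'-U)(V'-V)}{(1-UV)(1-U'V')}.
\]
Then $\cR=1$ when $U=U'$ or $V=V'$, and $\cR_{UV}+(1-UV)^{-2}\cR=0$. To check the equation, observe that $J\big(UV/(1-UV)\big)$ solves it, and that the maps
\[
U\mapsto\frac{U-U'}{1-V'U},\qquad V\mapsto\frac{V-V'}{1-U'V}
\]
preserve $(1-UV)^{-2}dU\,dV$ and turn $UV/(1-UV)$ into $\xi$.

Integrating $\p_V(\cR w_U)-\p_U(\cR_Vw)=\cR h$ over the rectangle gives
\begin{align*}
w(U',V')={}&w(U',0)+w(0,V')-\cR(0,0)w(0,0)\\
&-\int_0^{U'}(\cR_Uw)(U,0)\,dU-\int_0^{V'}(\cR_Vw)(0,V)\,dV+\iint\cR h .
\end{align*}
Along each axis $\xi$ is monotone, so the variation of $\cR$ there is at most $\|J'\|_{L^1}$. The lemma follows with $C_0=2+\|J\|_{L^\infty}+2\|J'\|_{L^1}$.
\end{proof}

\end{document}
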